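\documentclass[a4paper,10pt,leqno]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{problem}[equation]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\emb}{\operatorname{emb}}
\newcommand{\embt}{\operatorname{emb}^{\mathrm{top}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\wb}{\overline{w}}
\newcommand{\cA}{\mathcal{A}}

\title{Embedding dimensions, symmetric squares and highly connected manifolds}
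\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Haefliger from 1961, every closed smooth $d$--connected
manifold of dimension $n\geq 2d+3$ embeds in $\R^{2n-d}$. We show that for
every $d$ this bound is attained in infinitely many dimensions $n$, even if
topological embeddings are allowed. This confirms a conjecture of
A.~Skopenkov in a strong form. We also show that, along an arithmetic
progression of dimensions, $d$--connectedness improves Cohen's immersion
bound $2n-\alpha(n)$ by less than $d$ (for $d\geq4$).

The manifolds come from products of projective spaces by an iterated
symmetric square construction. The iteration drives the obstruction to high
connectivity into arbitrarily high Adams filtration, where it is killed by
the bottom cell of an Eilenberg--MacLane space.
\end{abstract}

\section{Introduction}

Let $M$ be a closed smooth manifold of dimension $n$. We study its embedding
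dimension
\begin{equation}
 \emb(M)\;:=\;\min\{\,p\mid M\text{ embeds smoothly in }\R^p\,\}
\end{equation}
and the analogous number $\embt(M)$, defined by means of injective continuous
maps. Whitney's bound $\emb(M)\leq 2n$ improves with the connectivity of $M$.
If $M$ is $d$--connected and $n\geq 2d+3$, then
\begin{equation}\label{eq:haefliger}
 \embt(M)\;\leq\;\emb(M)\;\leq\;2n-d
\end{equation}
by Haefliger's theorem \cite{H}. The piecewise linear counterpart is due to
Penrose, Whitehead, Zeeman and Irwin \cite{PWZ}, \cite{I}. Lower bounds come
from the Stiefel--Whitney classes of the stable normal bundle (cf.\ \cite{T},
\cite{W}):
\begin{equation}\label{eq:lower}
 \wb_j(M)\neq0\quad\Longrightarrow\quad\embt(M)>n+j .
\end{equation}
Thus equality holds in (\ref{eq:haefliger}) as soon as $\wb_{n-d-1}(M)\neq0$.

\begin{exa}\label{exa:proj}
\textbf{Projective spaces.} The real, complex or quaternionic projective
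space of dimension $2^a$ over its field is $d$--connected with $d=0$, $1$ or
$3$, resp. If $y$ generates the mod $2$ cohomology ring, then
$\wb=(1+y)^{-2^a-1}$ and hence $\wb_{n-d-1}=y^{2^a-1}\neq0$. The Cayley plane
gives one more manifold with $\wb_{n-d-1}\neq0$, where $(n,d)=(16,7)$. \qed
\end{exa}

Is (\ref{eq:haefliger}) best possible for other values of $d$? Haefliger and
Hirsch \cite{HH} identified the obstruction to saving one more dimension as a
normal Stiefel--Whitney class of degree $n-d-1$. Their theorem does not tell
whether this obstruction ever occurs. In his survey \cite[\S2, after the proof
of 2.7]{S} A.~Skopenkov conjectured that $2n-d$ ``cannot be significantly
decreased for some $(n,d)$'', and he gave the case $d=0$ and the projective
planes as evidence.

The difficulty is that the stable normal bundle must be trivial over the
$d$--skeleton and yet have a nonzero class very close to the top dimension.
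For instance, the first requirement holds for $\RP^{2^a+2^b-1}$, $a>b$, when
$b$ is about $d/2$. But then the last nonzero class $\wb_j$ has
$n-j=2^{b+1}-1$, which is exponential in $d$.

The closest earlier work is that of Davis and Wilson \cite{DW} and of Davis
\cite{D1}, \cite{D2} on the classes $\wb_j$ of orientable and spin manifolds.
Their sharp results for spin manifolds rest on detailed computations of the
connective $KO$--homology of Eilenberg--MacLane spaces. One of them yields
examples for $d=2$ (see section \ref{sec:proofs}). For $d\geq4$ we know of no
manifold with $\wb_{n-d-1}\neq0$ in the literature, apart from the Cayley
plane.

In this paper we prove that there is no $d$ for which the bound can be
decreased at all.

\begin{thm}\label{thm:sharp}
For every $d\geq0$ there are infinitely many $n$ such that some closed smooth
$d$--connected $n$--manifold $M$ has $\wb_{n-d-1}(M)\neq0$, and hence
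\[
 \embt(M)\;=\;\emb(M)\;=\;2n-d .
\]
If $d\geq4$, this holds for $n=2^a+d$ and all sufficiently large $a$.
\end{thm}

For $d\geq4$ this is a special case of the following result. Let $\alpha(q)$
be the number of ones in the binary expansion of $q$.

\begin{thm}\label{thm:main}
Let $h\geq4$ and $k:=h+2\lfloor h/4\rfloor$. There is an integer $N=N(h)$ with
the following property. For every positive multiple $q$ of $2^N$ and every
$m\geq h$ there exists a closed smooth manifold $M$ of dimension $q+m$ such
that
\begin{enumerate}[label=(\roman*)]
\item $\wb_{q-\alpha(q)}(M)\neq0$;
\item the stable normal bundle of $M$ is trivial over the $(k-1)$--skeleton;
\item $M$ is $(\min\{k,\,\alpha(q)+m\}-1)$--connected.
\end{enumerate}
\end{thm}

\begin{exa}
\textbf{Further extremal dimensions.} Let $1\leq j\leq2\lfloor h/4\rfloor$ and
$d=h+j-1$. Then (\ref{eq:haefliger}) is sharp in every dimension $n=q+h$ such
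that $2^{N(h)}$ divides $q$ and $\alpha(q)=j$. For $h=4$ we obtain
$4$--connected manifolds of dimension $2^a+4$ and $5$--connected manifolds of
dimension $2^a+2^b+4$, where $a>b\geq N(4)$. \qed
\end{exa}

Every closed smooth $n$--manifold, $n>1$, immerses in $\R^{2n-\alpha(n)}$
(cf.\ \cite{C}). Here, too, connectivity helps very little.

\begin{cor}\label{cor:imm}
Let $d\geq4$. There is an $N$ such that for all $n>d$ with $n\equiv d \pmod{2^N}$
the least dimension $p$ in which all closed smooth $d$--connected
$n$--manifolds immerse satisfies
\[
 2n-\alpha(n)-(d-\alpha(d))\;\leq\;p\;\leq\;2n-\alpha(n).
\]
\end{cor}

Let us outline the proof. Write $K_c=K(\F_2,c)$, let $\iota\in H^c(K_c)$ be
the fundamental class, and let $\chi\Sq$ be the inverse of the total Steenrod
square. Define
\begin{equation}\label{eq:phi}
 \varphi\colon H_*(K_c)\longrightarrow\F_2,\qquad
 \varphi(v):=\langle\chi\Sq\,\iota,\,v\rangle .
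\end{equation}
For a closed $n$--manifold $M$ and a class $u\colon M\to K_c$, Wu's formula gives
\begin{equation}\label{eq:wu}
 \varphi(u_*[M])\;=\;\langle\chi\Sq\,u,[M]\rangle\;=\;\langle\wb_{n-c}(M)\,u,[M]\rangle .
\end{equation}
So we need an element with $\varphi=1$ in a bordism group $E_n(K_c)$, where
$E$ is a bordism theory of manifolds with highly connected normal structure.
This translation goes back to Brown and Peterson \cite{BP} and is also the
starting point of \cite{DW}. We do not compute $E_*(K_c)$. Instead we begin
with a product of projective spaces, which lies in a weaker theory $R$, and
remove the obstruction to lifting it to $E$ in \textbf{two steps}.
\begin{enumerate}[label=\Roman*.]
\item \textbf{\itshape Raise the Adams filtration of the obstruction.} This is
done by a symmetric square operation $\Gamma$. It roughly doubles $n$ but
changes neither $c$ nor $\varphi$ (sections \ref{sec:DL}--\ref{sec:number}).
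\item \textbf{\itshape Multiply by the bottom class of $\boldsymbol{K_{h-1}}$.}
This raises $c$ only by $h-1$, and it kills all obstructions of high Adams
filtration (section \ref{sec:bordism}).
\end{enumerate}
Step II uses the thick subcategory theorem, and we obtain no explicit value of
$N(h)$.

\begin{problem}
Given $d$, find the least $n\geq 2d+3$ for which (\ref{eq:haefliger}) is sharp.
\end{problem}

\noindent\textbf{\itshape Conventions and notations.}
Homology and cohomology have coefficients in $\F_2$. We write $H=H\F_2$, and
$\Sph$ for the sphere spectrum. For a spectrum $A$ and a space $W$ we put
$A_n(W)=\pi_n(A\wedge W_+)$. In the Steenrod algebra $\cA$, the Milnor basis
element $\Sq(0,\ldots,0,i)$ with $i$ in position $t$ is denoted by $P_t(i)$,
and $P_t^s:=P_t(2^s)$. The letter $L$ stands for the sign representation of
the group $C_2$ and for the associated line bundle, and $\sigma:=w_1(L)$.
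Actions of $C_2$ on spectra are meant in the Borel sense.

An \emph{algebra} is an $E_\infty$--algebra which need not have a unit. Fibres
of algebra maps and smash products of algebras are again algebras. The
homology of an algebra carries Dyer--Lashof operations. They are natural and
additive, satisfy the Cartan formula, and commute with looping
(cf.\ \cite[Ch.~III]{BMMS}).

\section{The bordism theories $E$ and $R$}\label{sec:bordism}

In this section we set up our two bordism theories and prepare step II. From
now on we fix $h\geq4$ and $k=h+2\lfloor h/4\rfloor$.

The spectrum $\tau_{\geq1}\Sph$ has finite homotopy groups, so its
$2$--localization is a direct summand. Put
\[
 \bx:=\tau_{\geq1}\Sph_{(2)},\qquad \bx':=\tau_{\geq k}\Sph_{(2)},\qquad
 X:=\Omega^\infty\bx,\qquad X':=\Omega^\infty\bx'.
\]
The unit of real $K$--theory gives infinite loop maps $X'\to X\to BO$. Let $E$
and $R$ be the Thom spectra over $X'$ and $X$, resp. Together with the Thom
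class we get maps of $E_\infty$--ring spectra $E\to R\to H$
(cf.\ \cite[Ch.~IX]{LMS}). We define $Z$ and $I$ by the fibre sequences
\begin{equation}\label{eq:fibre}
 \Omega R\overset{\partial}{\longrightarrow}Z\longrightarrow E\longrightarrow R
 \qquad\text{and}\qquad I\longrightarrow\Sph\longrightarrow H .
\end{equation}
The first one consists of $E$--algebras, the second one of algebras. By
refining the Whitehead tower we obtain connected spectra
\begin{equation}\label{eq:tower}
 \bx'=\bx_\ell\longrightarrow\bx_{\ell-1}\longrightarrow\cdots\longrightarrow\bx_0=\bx,
 \qquad\ell\geq1,
\end{equation}
such that the cofibre of each arrow is a suspension of $H$.

Let $2+\lambda\in\pi^0(BC_2)$ be the transfer of $1$ along the universal double
covering. Then $\lambda$ is a reduced class, $\lambda^2=-2\lambda$, and
$\lambda$ maps to $L-1$ in real $K$--theory. We may view $\lambda$ as a map
$BC_2\to X$. If $2^\ell$ divides $n$, then $n\lambda$ lifts to $X'$ by
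(\ref{eq:tower}). For each such $n$ we fix a lifting. It is an
$E$--orientation of $nL$, i.e.\ it yields an equivalence
\begin{equation}\label{eq:orient}
 E\wedge S^{n}\;\simeq\;E\wedge S^{nL}
\end{equation}
of $E$--modules with $C_2$--action.

Next we study the Thom class $U\in H^0(E)$. The following two lemmas are
analogous to known facts about the Thom spectra of the connective covers of
$BO$ (compare \cite{BM} and \cite{Ho}).

\begin{lem}\label{lem:thom}
If $t\geq1$ and $s=\max\{0,h-t\}$, then $P_t^sU\neq0$.
\end{lem}

\begin{proof}
Let $B=(BC_2)^h$, so that $H^*(B)=\F_2[x_1,\ldots,x_h]$, and let
$\lambda_i\in\pi^0(B)$ come from the $i$th factor. Since
$2\lambda_i=-\lambda_i^2$, the class
\[
 \rho:=\prod_{i=1}^h(2+\lambda_i)-2^h
\]
is a signed sum of products of $h$ classes $\lambda_i$ (with repetitions).
Each $\lambda_i$ factors through $\tau_{\geq1}\Sph$. A product of four of them
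factors through $\tau_{\geq4}\Sph$, which equals $\tau_{\geq6}\Sph$ because
$\pi_4\Sph=\pi_5\Sph=0$. Hence $\rho$ factors through $\tau_{\geq k}\Sph$ and
defines a map $B\to X'$. The associated stable bundle is the sum of all line
bundles over $B$. Therefore $P_t(i)U$ pulls back to the Thom class of this
bundle, multiplied by the $i$th elementary symmetric function of the classes
$x^{2^t-1}$, $x\in H^1(B)$.

If $t\leq h$, choose a ring homomorphism $H^*(B)\to\F_{2^t}$ which is onto when
restricted to $H^1(B)$. It takes our symmetric function to
$\binom{2^{h-t}(2^t-1)}{i}$, and this is odd for $i=2^{h-t}$.

If $t\geq h$ and $i=1$, consider the monomial
$x_1x_2^2\cdots x_{h-1}^{2^{h-2}}x_h^{2^t-2^{h-1}}$. It occurs in $x^{2^t-1}$
precisely when $x=x_1+\cdots+x_h$. Hence $\sum_x x^{2^t-1}\neq0$.
\end{proof}

Recall that $(P_t^s)^2=0$ when $s<t$.

\begin{lem}\label{lem:margolis}
If $s<t$ and $s+t\geq h$, then $H^*(E)$ is acyclic with respect to $P_t^s$.
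\end{lem}

\begin{proof}
Let $\partial_i$ be the operator on the connected commutative algebra $H_*(E)$
which is dual to $P_t(i)$. Then
$\partial_i(xy)=\sum_j\partial_jx\cdot\partial_{i-j}y$. Let $J$ be the ideal of
elements of positive degree.

By lemma \ref{lem:thom} there is a least $s_0\leq s$ with $P_t^{s_0}U\neq0$. Put
$a=2^{s_0}$ and $b=2^{s-s_0}$. For $0<i<a$ the operation $P_t(i)$ is a product
of operations $P_t^{j}$ with $j<s_0$. So it kills $U$, and $\partial_iJ\subset J$.
It follows that
\[
 \partial_i(J^p)\subset J^{p-\lfloor i/a\rfloor}\qquad\text{for all } i,p,
\]
where $J^p=H_*(E)$ for $p\leq0$. Choose a homogeneous element $e$ with
$\partial_ae=1$. Then $\partial_ie\in J$ for $i<a$, and
\[
 \partial_{ab}(e^bx)+e^b\,\partial_{ab}x\;=\;x+\sum_{0<i<a}(\partial_ie)^b\,\partial_{(a-i)b}\,x .
\]
As an operator in $x$, the last sum preserves degrees and raises the $J$--adic
filtration, since $\lfloor(a-i)b/a\rfloor<b$. So the right hand side is an
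automorphism of $H_*(E)$. The left hand side shows that it is a nullhomotopic
chain map for the differential $\partial_{ab}$, which is dual to $P_t^s$.
\end{proof}

\begin{prop}\label{prop:V}
There exist an integer $r\geq1$, a finite $2$--local spectrum $V$ and a
factorization
\[
 S^{h-1}\overset{\beta}{\longrightarrow}V\longrightarrow\Sigma^\infty K_{h-1}
\]
of the bottom class such that the map $Z\wedge I^{\wedge r}\wedge V\to Z\wedge V$
is nullhomotopic.
\end{prop}

\begin{proof}
By a theorem of Mitchell \cite{Mt} there is a finite $2$--local spectrum $V_0$
of type $h-1$ whose cohomology is free over the subalgebra $\cA(h-2)$. Thus
$H^*(V_0)$ is $P_t^s$--acyclic whenever $s<t$ and $s+t\leq h-1$. A tensor
product of bounded below $\cA$--modules is $P_t^s$--acyclic if one factor is
(filter the other factor by degree). By lemma \ref{lem:margolis},
$H^*(E\wedge V_0)$ is therefore $P_t^s$--acyclic for all $s<t$. According to
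Adams and Margolis \cite{AM} such a bounded below module is free over $\cA$.
Being $2$--local, bounded below and of finite type, $E\wedge V_0$ is then a
wedge of suspensions of $H$.

Since $Z$ is an $E$--module, $Z\wedge V_0$ is a retract of the $H$--module
$Z\wedge E\wedge V_0$. Hence $Z\wedge I\wedge V_0\to Z\wedge V_0$ is null. The
finite $2$--local spectra $V$ for which $Z\wedge I^{\wedge r}\wedge V\to Z\wedge V$
is null for some $r$ form a thick subcategory. By the thick subcategory theorem
\cite{HS} it contains all finite spectra of type $\geq h-1$.

It remains to factor the bottom class through such a spectrum. We use theorem E
of \cite{CSY}: if a $2$--local ring spectrum annihilates a finite spectrum of
type $j+1$, then it annihilates the reduced suspension spectrum of every
$j$--connected $\pi$--finite space. Take $j=h-2$, the ring spectrum
$L^f_{h-2}\Sph$ and the space $K_{h-1}$. The finite localization $L^f_{h-2}$ is
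smashing, and its acyclic $2$--local spectra are the filtered colimits of finite
spectra of type $\geq h-1$ (cf.\ \cite{Mi}). So $\Sigma^\infty K_{h-1}$ is such a
colimit, and the bottom class factors through one of its terms.
\end{proof}

\section{Dyer--Lashof operations in the relative theory}\label{sec:DL}

In this section we show that long composites of Dyer--Lashof operations vanish
on $H_*(Z)$. We first treat a single stage of the tower (\ref{eq:tower}).

\begin{lem}\label{lem:stage}
Let $\by'\to\by$ be a map of connected spectra of finite type whose cofibre is
a suspension of $H$, and let $f\colon Y'\to Y$ be the induced map of infinite
loop spaces. Then every Dyer--Lashof operation maps $H_*(Y)$ into $\im f_*$ and
vanishes on $\Ker f_*$.
\end{lem}

\begin{proof}
Consider the composite
\[
 \theta_Y\colon\ Y\times BC_2\overset{\Delta}{\longrightarrow}(Y\times Y)_{hC_2}
 \overset{\mu}{\longrightarrow}Y
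\]
of the diagonal and the structure map. It is induced by the map of spectra
$1\wedge(2+\lambda)\colon\by\wedge(BC_2)_+\to\by$. This map and its analogue
for $\by'$ form a commutative square. The induced map of cofibres is a
suspension of $H\wedge(2+\lambda)$. It is null, since it is $H$--linear and
zero on homotopy groups. Hence the square has a diagonal. We obtain a map
$\widetilde\theta\colon Y\times BC_2\to Y'$ with
\begin{equation}\label{eq:theta}
 \theta_Y\simeq f\circ\widetilde\theta,\qquad
 \theta_{Y'}\simeq\widetilde\theta\circ(f\times1).
\end{equation}

We use lower indices, so that $Q_j$ takes degree $p$ to degree $2p+j$. Given a
homogeneous class $w\in H^*(Y)$, define $w_j\in H^{(|w|-j)/2}(Y)$ by
$\langle w_j,e\rangle=\langle w,Q_je\rangle$. Modulo transfers, $\mu^*w$ is the
sum over $j$ of $\sigma^j$ times the external square of $w_j$. Since $\Delta^*$
kills transfers, Steenrod's definition of the squares gives
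\[
 \theta_Y^*w\;=\;\sum_{j}\sum_{i}\sigma^{j+|w_j|-i}\,\Sq^iw_j .
\]
Suppose that $\theta_Y^*w$ has all its coefficients in an $\cA$--submodule
$J\subset H^*(Y)$. Then all $w_j$ lie in $J$, by induction on their degree.
Indeed, the coefficient of $\sigma^{j+|w_j|}$ is $w_j$ plus a sum of squares
$\Sq^iw_{j'}$ with $|w_{j'}|<|w_j|$. The same holds for $Y'$.

If $f^*w=0$, then (\ref{eq:theta}) allows us to take $J=0$. Thus every class
$Q_je$ annihilates $\Ker f^*$ and so lies in $\im f_*$. For an arbitrary
$w\in H^*(Y')$ we may take $J=\im f^*$, again by (\ref{eq:theta}). Thus
$\langle w,Q_je\rangle=\langle w_j,e\rangle=0$ whenever $f_*e=0$.
\end{proof}

\begin{prop}\label{prop:DL}
Every composite of $2\ell$ Dyer--Lashof operations vanishes on $H_*(Z)$.
\end{prop}

\begin{proof}
Apply lemma \ref{lem:stage} successively to the stages of (\ref{eq:tower}). It
shows that every composite of $\ell$ operations maps $H_*(X)$ into the image of
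$H_*(X')$ and vanishes on the kernel of $H_*(X')\to H_*(X)$. The Thom
isomorphism commutes with the operations (cf.\ \cite[IX.7]{LMS}), so the same is
true for $H_*(E)\to H_*(R)$. Now use the exact sequence
\[
 H_{*+1}(E)\longrightarrow H_{*+1}(R)\overset{\partial}{\longrightarrow}H_*(Z)
 \longrightarrow H_*(E)\longrightarrow H_*(R),
\]
whose maps commute with the operations. The first $\ell$ operations take
$H_*(Z)$ into $\im\partial$, and the next $\ell$ operations kill $\im\partial$.
\end{proof}

\section{The symmetric square operation $\Gamma$}\label{sec:Gamma}

In this section we construct $\Gamma$ and carry out step I. Quadratic
constructions are a standard way to propagate information in the Adams spectral
sequence (cf.\ \cite[Ch.~IV--VI]{BMMS}). Ours uses the addition of $K_c$ instead
of the cup product, and this is why $c$ does not grow.

Let $c\geq1$, and let $K=K_c$ be the usual simplicial $\F_2$--vector space, so
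that simplicial maps to $K$ are normalized $c$--cocycles. For a finite
simplicial set $W$ put
\[
 W^\star:=(W\times W)/\Delta .
\]
This pointed $C_2$--complex is built from finitely many free cells. Hence the
norm map
\begin{equation}\label{eq:norm}
 (G\wedge W^\star)_{hC_2}\longrightarrow(G\wedge W^\star)^{hC_2}
\end{equation}
is an equivalence for every spectrum $G$ with $C_2$--action. Since $2=0$ in $K$,
each map $u\colon W\to K$ induces a pointed map
\[
 u^+\colon W^\star/C_2\longrightarrow K,\qquad\{x,x'\}\longmapsto u(x)+u(x').
\]

Now let $A$ be an $E$--algebra and let $n$ be a positive multiple of $2^\ell$.
Given $y'\colon S^n\to A\wedge W_+$, the orientation (\ref{eq:orient}) and the
multiplication of $A$ yield the equivariant map
\begin{equation}\label{eq:square}
 S^{2n}\longrightarrow E\wedge S^{n+nL}
 \xrightarrow{\,1\wedge y'\wedge y'\,}E\wedge A\wedge A\wedge(W\times W)_+
 \longrightarrow A\wedge W^\star .
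\end{equation}
Here $C_2$ acts trivially on $S^{2n}$ and on the last copy of $A$. By
(\ref{eq:norm}) this map determines a class
$D(y')\in\widetilde A_{2n}(W^\star/C_2)$, which is natural in $W$ and in $A$.
Every $y\in A_n(K)$ has the form $u_*y'$ for some $u\colon W\to K$, and we define
\begin{equation}\label{eq:Gamma}
 \Gamma\colon A_n(K)\longrightarrow\widetilde A_{2n}(K)\subset A_{2n}(K),\qquad
 \Gamma(y):=u^+_*D(y').
\end{equation}
This is well defined because $A_n(K)$ is the colimit over the finite simplicial
subsets of $K$. The operation $\Gamma$ commutes with maps of $E$--algebras and
satisfies $\Gamma(0)=0$. We will not need additivity.

For the $E$--algebra $A\wedge H$ we have $(A\wedge H)_*(K)=H_*(A)\otimes H_*(K)$.

\begin{lem}\label{lem:coeff}
Let $F\subset H_*(A)$ be a graded subspace. Let $F'$ be the $H_*(E)$--submodule
generated by all products of two elements of $F$ and by all values of
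Dyer--Lashof operations on $F$. Then $\Gamma$ maps the degree $n$ part of
$F\otimes H_*(K)$ into $F'\otimes H_*(K)$.
\end{lem}

\begin{proof}
Write $y=u_*y'$ with $y'\in F\otimes H_*(W)$. There are a finite free
$H$--module $Y$ and an $H$--linear map $Y\to A\wedge H$, with image in $F$ on
homotopy groups, such that $y'$ comes from $Y\wedge W_+$. Put
$G:=E\wedge(Y\wedge_HY)$. Multiplication gives an equivariant $H$--linear map
$G\to A\wedge H$, and (\ref{eq:square}) factors through $G\wedge W^\star$. By the
naturality of (\ref{eq:norm}), $\Gamma(y)$ lies in the image of
\[
 \pi_*(G\wedge W^\star)_{hC_2}\longrightarrow
 \pi_*(G_{hC_2})\otimes\widetilde H_*(K)\longrightarrow H_*(A)\otimes H_*(K).
\]
Now $\pi_*(G_{hC_2})=H_*(E)\otimes\pi_*(Y\wedge_HY)_{hC_2}$. The second factor is
spanned by the classes which define the products and the Dyer--Lashof
operations of elements of $\pi_*Y$. So $\pi_*(G_{hC_2})$ maps into $F'$.
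\end{proof}

\begin{prop}\label{prop:filtration}
Let $x\in R_{n+1}(K)=(\Omega R)_n(K)$, where $n$ is a positive multiple of
$2^\ell$. For every $i\geq0$ the class $\partial\,\Gamma^{2\ell i}(x)\in Z_*(K)$
lifts to $(Z\wedge I^{\wedge i})_*(K)$.
\end{prop}

\begin{proof}
Put $A_i:=Z\wedge I^{\wedge i}$. Then $A_{i+1}\to A_i\to A_i\wedge H$ is a fibre
sequence of $E$--algebras. Define
\[
 F_0:=\Ker\big(H_*(Z)\to H_*(E)\big),\qquad
 F_i:=H_*(A_i)=H_*(Z)\otimes H_*(I)^{\otimes i}\quad(i\geq1).
\]
These are $H_*(E)$--modules which are closed under Dyer--Lashof operations. All
products vanish in $F_i$. Indeed, $Z$ and $I$ are fibres of maps of unital
algebras, so their multiplications factor up to homotopy as
\[
 Z\wedge Z\to E\wedge Z\to Z\qquad\text{and}\qquad I\wedge I\to\Sph\wedge I=I ,
\]
and $I\to\Sph$ is zero in homology.

Let $F_i^{(p)}\subset F_i$ be the $H_*(E)$--submodule generated by the values of
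all $p$--fold composites of operations on $F_i$. By the Cartan formula each
operation maps $F_i^{(p)}$ into $F_i^{(p+1)}$. By proposition \ref{prop:DL} and
the Cartan formula, $F_i^{(2\ell)}=0$. So lemma \ref{lem:coeff} shows that
\begin{equation}\label{eq:nil}
 \Gamma^{2\ell}=0\quad\text{on } F_i\otimes H_*(K).
\end{equation}

We now construct the liftings $y_i\in(A_i)_*(K)$ inductively, starting with
$y_0=\partial x$. The image of $y_i$ in $H_*(A_i)\otimes H_*(K)$ lies in
$F_i\otimes H_*(K)$; for $i=0$ this follows from (\ref{eq:fibre}). By
(\ref{eq:nil}) and naturality, $\Gamma^{2\ell}(y_i)$ maps to zero in
$(A_i\wedge H)_*(K)$. Hence it lifts to a class $y_{i+1}\in(A_{i+1})_*(K)$. By
naturality again, $y_i$ maps to
$\Gamma^{2\ell i}(\partial x)=\partial\,\Gamma^{2\ell i}(x)$.
\end{proof}

Note that the number of iterations depends neither on $n$ nor on $c$.

\section{Computing the characteristic number}\label{sec:number}

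In this section we show that $\Gamma$ preserves the number $\varphi$
(cf.\ (\ref{eq:phi})). For the $E$--algebra $\Omega H$ our operation takes the form
$\Gamma\colon H_{n+1}(K_c)\to H_{2n+1}(K_c)$.

We need two classical formulas for symmetric squares (compare \cite{W}). Let $M$
be a closed smooth manifold of dimension $n+1$ with an ordered triangulation.
Let $z\in\widetilde H_{2n+2}(M^\star/C_2)$ be the fundamental class of the open
manifold $(M\times M\setminus\Delta)/C_2$, and let
\[
 \delta\colon H^*(M)\longrightarrow\widetilde H^{*+1}(M^\star/C_2)
\]
be the coboundary of the pair $((M\times M)/C_2,\Delta)$. The target of $\delta$
is a module over $\F_2[\sigma]$.

\begin{lem}\label{lem:classical}
\begin{enumerate}[label=(\roman*)]
\item If $w\in H^*(M)$ and $j+|w|=2n+1$, then
$\langle\sigma^j\delta w,z\rangle=\langle\chi\Sq\,w,[M]\rangle$.
\item For every $u\colon M\to K_c$ we have $\sigma u^+=\delta u$ in
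$\widetilde H^{c+1}(M^\star/C_2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Remove an invariant open tubular neighbourhood of $\Delta$ and divide by
$C_2$. The boundary of the resulting manifold is the projective bundle $P(TM)$,
and $\sigma$ restricts to its tautological class. Integration along the fibre
takes $\sigma^j$ to $\wb_{j-n}(M)$. Hence
\[
 \langle\sigma^j\delta w,z\rangle=\langle\sigma^jw,[P(TM)]\rangle
 =\langle\wb_{j-n}(M)\,w,[M]\rangle ,
\]
and (\ref{eq:wu}) applies.

(ii) Let $g$ be the involution on the cochain complex $C=C^*(M\times M,\Delta)$.
Multiplication by $\sigma$ is the connecting homomorphism of the sequence
\[
 0\longrightarrow C^g\longrightarrow C\xrightarrow{\,1+g\,}C^g\longrightarrow0 .
\]
Let $\widetilde u$ be the invariant cochain on $M\times M$ which equals $u$ on
$\Delta$ and vanishes on all other simplices. Then
$\mathrm{pr}_1^*u+\widetilde u$ lies in $C$, and $1+g$ maps it to $u^+$. Its
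coboundary equals that of $\widetilde u$ and so represents $\delta u$.
\end{proof}

\begin{prop}\label{prop:phi}
Let $n$ be a positive multiple of $2^\ell$ and $c=\alpha(n)+1$. Then
$\varphi(\Gamma v)=\varphi(v)$ for all $v\in H_{n+1}(K_c)$.
\end{prop}

\begin{proof}
By Thom's theorem we may write $v=u_*[M]$ with $M$ as above. The multiplication
of $\Omega H$ is the smash product of the multiplication of $H$ with the map
$S^{-1-L}\to S^{-1}$ which is dual to the diagonal of $S^1$. Under the Thom
isomorphism this map becomes the Euler class $\sigma$. Thus
$D([M])=\sigma\cap z'$, where $z'$ corresponds under (\ref{eq:norm}) to the
equivariant square of $[M]$. The transfer of $z'$ to $M^\star$ is the image of
$[M\times M]$, so $z'=z$. Therefore
\begin{equation}\label{eq:GammaH}
 \Gamma v=u^+_*(\sigma\cap z).
\end{equation}

Write $2n=\sum_{t\in T}2^t$ with $T=\{t_1<\cdots<t_{c-1}\}$. Since $n$ is even,
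$t_1\geq2$. For $T'\subset T$ let $P_{T'}$ be the product of the commuting
derivations $P_t^0$, $t\in T'$. On a class $x$ of degree one we have
\[
 P_t^0x=x^{2^t}\qquad\text{and}\qquad\chi\Sq\,x=\sum_{i\geq0}x^{2^i}.
\]
Recall that two stable operations agree on $\iota\in H^c(K_c)$ if they agree on
the product $x_1\cdots x_c\in H^c((BC_2)^c)$.

Now $\chi\Sq(x_1\cdots x_c)$ is the sum of all monomials whose $c$ exponents are
powers of two. Since $\alpha(2n+1)=c$, the exponents in degree $2n+1$ are
$1,2^{t_1},\ldots,2^{t_{c-1}}$ in some order. So the component of
$\chi\Sq\,\iota$ in this degree is $P_T\iota$. By (\ref{eq:GammaH}),
\[
 \varphi(\Gamma v)=\langle\sigma P_Tu^+,z\rangle .
\]
Lemma \ref{lem:classical}(ii) and the Leibniz rule give, for all $T'\subset T$,
\[
 \delta P_{T'}u=\sigma P_{T'}u^++\sum_{t\in T'}\sigma^{2^t}P_{T'\setminus t}\,u^+ .
\]
Substituting this into the right hand side of the next formula, where the terms
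indexed by two different elements of $T$ cancel in pairs, we find
\[
 \sigma P_Tu^+=\delta P_Tu+\sum_{t\in T}\sigma^{2^t-1}\,\delta P_{T\setminus t}\,u .
\]
If $T'$ contains $t_{c-1}$, then $P_{T'}u$ has degree at least
$2^{t_{c-1}}+1>n+1$ and vanishes. Put $T_0=\{t_1,\ldots,t_{c-2}\}$. Then lemma
\ref{lem:classical}(i) yields
\[
 \varphi(\Gamma v)=\langle\chi\Sq\,P_{T_0}u,[M]\rangle .
\]

It remains to compare $\chi\Sq\,P_{T_0}(x_1\cdots x_c)$ with
$\chi\Sq(x_1\cdots x_c)$ in degree $n+1$. Both involve only monomials whose
exponents are powers of two. As $\alpha(n+1)=c$, these exponents are
$1,2^{t_1-1},\ldots,2^{t_{c-1}-1}$ in some order. Such a monomial occurs once in
the second expression. Its coefficient in the first one is the number of its
divisors whose exponents are $1,1,2^{t_1},\ldots,2^{t_{c-2}}$ in some order.
There is exactly one such divisor: by descending induction on $i$, the exponent
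$2^{t_i}$ must be assigned to the variable which has exponent $2^{t_{i+1}-1}$ in
the given monomial. Hence the two expressions agree, and
$\varphi(\Gamma v)=\langle\chi\Sq\,u,[M]\rangle=\varphi(v)$.
\end{proof}

\section{Highly connected manifolds}\label{sec:proofs}

In this section we combine our two steps and deduce the results stated in the
introduction. We apply $\varphi$ to a bordism class by way of its underlying
homology class.

\begin{proof}[Proof of theorem \ref{thm:main}]
Take $r$, $V$ and $\beta$ from proposition \ref{prop:V}. Choose
$N\geq\ell+2\ell r$ such that $2^N\geq2k$. Then $q=2^{2\ell r}q_0$, where $q_0$ is
a positive multiple of $2^\ell$. Put $j=\alpha(q)$ and write
$q_0=2^{a_1}+\cdots+2^{a_j}$. Consider
\[
 M_0:=S^1\times\RP^{2^{a_1}}\times\cdots\times\RP^{2^{a_j}} ,
\]
and let $u_0\in H^{j+1}(M_0)$ be the product of the generators of degree one of
the factors. The stable normal bundle of $\RP^{2^a}$ is the image of
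$-(2^a+1)\lambda$ and hence lifts to $X$. So $(M_0,u_0)$ defines a class
$x\in R_{q_0+1}(K_{j+1})$, and $\varphi(x)=\langle\chi\Sq\,u_0,[M_0]\rangle=1$.

\emph{Step I.} Apply the operation $\Gamma$ of the algebra $\Omega R$ and put
\[
 x':=\Gamma^{2\ell r}(x)\in R_{q+1}(K_{j+1}).
\]
Doubling does not change $\alpha$, and $\Gamma$ commutes with
$\Omega R\to\Omega H$. Hence $\varphi(x')=1$ by proposition \ref{prop:phi}. By
proposition \ref{prop:filtration} the class $\partial x'$ lifts to
$Z\wedge I^{\wedge r}$.

\emph{Step II.} By proposition \ref{prop:V} it follows that
$\partial x'\wedge\beta=0$. In view of (\ref{eq:fibre}), $x'\wedge\beta$ lifts to
$\pi_{q+h}(E\wedge(K_{j+1})_+\wedge V)$. Suspend such a lifting $m-h$ times and
push it forward along the stable map
\[
 (K_{j+1})_+\wedge V\wedge S^{m-h}\longrightarrow
 K_{j+1}\wedge K_{h-1}\wedge S^{m-h}\longrightarrow K_c,\qquad c:=j+m ,
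\]
where the second arrow classifies the product of the fundamental classes. We
obtain an element of $E_n(K_c)$, $n=q+m$. Its homology class is the image of the
product of the class of $x'$ with the bottom classes of $K_{h-1}$ and $S^{m-h}$.
Since $\chi\Sq$ is multiplicative, $\varphi$ takes the value $1$ on it.

By the Pontryagin--Thom theorem this element is represented by a closed smooth
$n$--manifold $M$ with a map $(\nu,u)\colon M\to X'\times K_c$, where $\nu$ lifts
the stable normal bundle. The target is simply connected and of finite type. By
surgery below the middle dimension (cf.\ \cite[\S3]{Kr}) we may assume, within
the same bordism class, that $(\nu,u)$ is $\lfloor n/2\rfloor$--connected. Now
(\ref{eq:wu}) gives $\langle\wb_{n-c}(M)\,u,[M]\rangle=1$. As $n-c=q-\alpha(q)$,
this proves (i). Claim (ii) holds because $X'$ is $(k-1)$--connected. Claim (iii)
holds because $X'\times K_c$ is $(\min\{k,c\}-1)$--connected and $n\geq2k$.
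\end{proof}

\begin{proof}[Proof of theorem \ref{thm:sharp}]
For $d\geq4$ apply theorem \ref{thm:main} with $h=m=d$ and $q=2^a$,
$a\geq N(d)$. Here $k\geq d+2$ and $\alpha(q)+m=d+1$. So $M$ is $d$--connected of
dimension $n=2^a+d$, and $q-\alpha(q)=n-d-1$.

For $d=0,1,3$ use example \ref{exa:proj}.

For $d=2$ we use the following theorem of Davis \cite[Corollary 16.2]{D1}: for
every $a\geq3$ there is a closed spin manifold $M_1$ of dimension $2^a$ with
$\wb_{2^a-2}(M_1)\neq0$. Put $n=2^a+1$. By Poincar\'e duality there is a class
$u\in H^3(M_1\times S^1)$ with $\wb_{n-3}\,u\neq0$. Surgery over
$B\mathrm{Spin}\times K_3$ turns $M_1\times S^1$ into a $2$--connected manifold
and preserves this characteristic number.

In all cases the embedding dimensions follow, for $n\geq 2d+3$, from
(\ref{eq:haefliger}) and (\ref{eq:lower}).
\end{proof}

\begin{proof}[Proof of corollary \ref{cor:imm}]
The upper bound is Cohen's theorem \cite{C}. For the lower bound take $h=m=d$ and
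$q=n-d$ in theorem \ref{thm:main}, with $N$ chosen as in its proof. We get a
$d$--connected $n$--manifold which does not immerse with codimension less than
$q-\alpha(q)$. Since $2^N>d$, we have $\alpha(q)=\alpha(n)-\alpha(d)$. Hence
$p\geq n+q-\alpha(q)=2n-\alpha(n)-(d-\alpha(d))$.
\end{proof}

\begin{thebibliography}{BMMS}

\bibitem[AM]{AM} J.~F.~Adams and H.~R.~Margolis, \emph{Modules over the Steenrod
algebra}, Topology 10 (1971), 271--282.

\bibitem[BM]{BM} A.~P.~Bahri and M.~Mahowald, \emph{Stiefel--Whitney classes in
$H^*BO\langle\varphi(r)\rangle$}, Proc. Amer. Math. Soc. 83 (1981), 653--655.

\bibitem[BP]{BP} E.~H.~Brown and F.~P.~Peterson, \emph{Relations among
characteristic classes I}, Topology 3 (1964), suppl.~1, 39--52.

\bibitem[BMMS]{BMMS} R.~R.~Bruner, J.~P.~May, J.~E.~McClure and M.~Steinberger,
\emph{$H_\infty$ ring spectra and their applications}, Lecture Notes in Math.
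1176, Springer, 1986.

\bibitem[CSY]{CSY} S.~Carmeli, T.~M.~Schlank and L.~Yanovski, \emph{Ambidexterity
in chromatic homotopy theory}, Invent. Math. 228 (2022), 1145--1254;
arXiv:1811.02057.

\bibitem[C]{C} R.~L.~Cohen, \emph{The immersion conjecture for differentiable
manifolds}, Ann. of Math. 122 (1985), 237--328.

\bibitem[D1]{D1} D.~M.~Davis, \emph{The connective $KO$ theory of the
Eilenberg--MacLane space $K(\mathbb{Z}/2,2)$}, arXiv:2502.14982.

\bibitem[D2]{D2} D.~M.~Davis, \emph{Spin manifolds with nonzero dual
Stiefel--Whitney classes of large grading}, arXiv:2608.11527.

\bibitem[DW]{DW} D.~M.~Davis and W.~S.~Wilson, \emph{Stiefel--Whitney classes and
immersions of orientable and Spin manifolds}, Topology Appl. 307 (2022), 107780.

\bibitem[H]{H} A.~Haefliger, \emph{Plongements diff\'erentiables de vari\'et\'es
dans vari\'et\'es}, Comment. Math. Helv. 36 (1961), 47--82.

\bibitem[HH]{HH} A.~Haefliger and M.~W.~Hirsch, \emph{On the existence and
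classification of differentiable embeddings}, Topology 2 (1963), 129--135.

\bibitem[HS]{HS} M.~J.~Hopkins and J.~H.~Smith, \emph{Nilpotence and stable
homotopy theory II}, Ann. of Math. 148 (1998), 1--49.

\bibitem[Ho]{Ho} M.~Hovey, \emph{$v_n$--elements in ring spectra and applications
to bordism theory}, Duke Math. J. 88 (1997), 327--356.

\bibitem[I]{I} M.~C.~Irwin, \emph{Embeddings of polyhedral manifolds}, Ann. of
Math. 82 (1965), 1--14.

\bibitem[Kr]{Kr} M.~Kreck, \emph{Surgery and duality}, Ann. of Math. 149 (1999),
707--754.

\bibitem[LMS]{LMS} L.~G.~Lewis, J.~P.~May and M.~Steinberger, \emph{Equivariant
stable homotopy theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Mi]{Mi} H.~Miller, \emph{Finite localizations}, Bol. Soc. Mat. Mexicana
37 (1992), 383--389.

\bibitem[Mt]{Mt} S.~A.~Mitchell, \emph{Finite complexes with $A(n)$--free
cohomology}, Topology 24 (1985), 227--246.

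\bibitem[PWZ]{PWZ} R.~Penrose, J.~H.~C.~Whitehead and E.~C.~Zeeman,
\emph{Imbedding of manifolds in euclidean space}, Ann. of Math. 73 (1961),
613--623.

\bibitem[S]{S} A.~Skopenkov, \emph{Embedding and knotting of manifolds in
Euclidean spaces}, in: Surveys in contemporary mathematics, London Math. Soc.
Lecture Note Ser. 347 (2008), 248--342; arXiv:math/0604045.

\bibitem[T]{T} R.~Thom, \emph{Espaces fibr\'es en sph\`eres et carr\'es de
Steenrod}, Ann. Sci. \'Ecole Norm. Sup. 69 (1952), 109--182.

\bibitem[W]{W} W.-T.~Wu, \emph{A theory of imbedding, immersion, and isotopy of
polytopes in a euclidean space}, Science Press, Peking, 1965.

\end{thebibliography}

\end{document}
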